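\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\M}[1]{\mathcal{#1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\title{Non-minimal Yang--Mills connections on four-manifolds without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a closed oriented four-manifold $X$ which is neither an integral homology sphere nor $\CP$, we show that for an open and dense set of metrics the trivial $SU(2)$-bundle over $X$ carries a Yang--Mills connection which is not an instanton. If $H_1(X;\Z)\neq0$ this holds for every metric. The essential case is that of a semi-definite intersection form, where the solutions are necessarily irreducible. The proof combines a strict estimate \`a la Brezis--Coron and Taubes, applied along a whole cycle of gluing points, with a formula for the Chern class of the resulting family of connections.
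\end{abstract}

\section{Introduction}

Let $X$ be a closed, connected, oriented four-manifold with a smooth metric $g$. We identify $SU(2)$ with the unit quaternions and its Lie algebra with $\im\HH$, endowed with the Euclidean norm, and we regard an $SU(2)$-bundle $V\to X$ as a quaternionic line bundle. The Yang--Mills energy of a connection $A$ on $V$ is
$$E(A):=\frac1{4\pi^2}\int_X|F_A|^2\,dv_g=E^+(A)+E^-(A),$$
where $E^\pm$ are the contributions of the self-dual and anti-self-dual parts $F_A^\pm$ of the curvature. It is conformally invariant, and its critical points, i.e.\ the solutions of $d_A^*F_A=0$, are the Yang--Mills connections. The bundle is determined by its \emph{charge}
\begin{equation}\label{charge}
\kappa(V):=-c_2(V)[X]=E^+(A)-E^-(A)\in\Z .
\end{equation}
Hence $E\ge|\kappa|$, with equality exactly for the \emph{instantons}, for which $F^-_A=0$ or $F_A^+=0$. On the trivial bundle the instantons are the flat connections. Since the infimum of $E$ always equals $|\kappa|$, minimization can produce nothing but instantons. It is an old problem to decide whether other, \emph{non-minimal}, critical points exist. On the round sphere this was settled in 1989:

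\begin{thmx}[Sibner--Sibner--Uhlenbeck \cite{SSU}]
The trivial $SU(2)$-bundle over the round $\sph^4$ carries non-flat Yang--Mills connections.
\end{thmx}

Further examples are due to Sadun and Segert \cite{SS}, Bor \cite{Bor}, Wang \cite{Wang}, Parker \cite{Par} and Gritsch \cite{Gri}, among others. All of these use symmetries of the metric. One also obtains solutions from the spin connection of a metric with harmonic curvature. For a general metric Taubes \cite{Tau88} developed a framework for Morse theory, but to our knowledge there was no four-manifold on which irreducible non-minimal $SU(2)$ solutions were known to exist for all metrics, or for generic ones. The situation differs for $SO(3)$-bundles with $w_2\ne0$, where minimizers need not be instantons, see Sedlacek \cite{Sed} and Yin \cite{Yin}.

The aim of this paper is to show that topology can take the place of symmetry, as it does for the critical Sobolev exponent in the work of Bahri and Coron \cite{BaC}.

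\begin{thm}\label{mainthm}
Assume that $X$ is neither an integral homology sphere nor diffeomorphic to $\CP$ (with either orientation). Then, for a $C^\infty$-open and dense set of metrics, the trivial $SU(2)$-bundle over $X$ carries a smooth non-flat Yang--Mills connection. If $H_1(X;\Z)\ne0$, or if the intersection form is indefinite, this holds for every metric.
\end{thm}

The indefinite case is classical and is included only for completeness: Hodge theory provides abelian solutions. In the remaining cases we can orient $X$ so that $b^-(X)=0$. Then every harmonic $2$-form is self-dual, so that every reducible Yang--Mills connection is an instanton, and the problem is genuinely nonlinear. Our contribution consists of the next two theorems.

\begin{thm}\label{thmloop}
Let $b^-(X)=0$ and $H_1(X;\Z)\neq0$. Then for every metric the trivial $SU(2)$-bundle carries an irreducible Yang--Mills connection with $0<E<2$.
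\end{thm}

This applies, for instance, to all metrics on $\sph^1\times Y$, where $Y$ is a rational homology $3$-sphere, and on connected sums of such manifolds.

If $b^-(X)=0<b^+(X)$, the intersection form is diagonalizable over $\Z$ by Donaldson's theorem \cite{Don}, so we can fix $e\in H^2(X;\Z)$ with $e^2=1$. Let $\omega_g$ be the harmonic form representing $e$. It is a section of the rank $3$ bundle $\Lambda^+$, and we call a zero of $\omega_g$ \emph{transverse} if $\nabla\omega_g$ has rank $3$ there.

\begin{thm}\label{thmsurf}
Let $b_1(X)=b^-(X)=0<b^+(X)$. Assume that either
\begin{enumerate}
\item[(i)] $\omega_g$ has at least one transverse zero, or
\item[(ii)] $\omega_g$ has no zeros and $X$ is not diffeomorphic to $\CP$.
\end{enumerate}
Then the trivial $SU(2)$-bundle carries an irreducible Yang--Mills connection with $0<E<2$.
\end{thm}

In particular such connections exist for generic metrics on the connected sum of $n\ge2$ copies of $\CP$.

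Our starting point is the scheme of Brezis and Coron \cite{BC}, in the form in which Hyder and Martinazzi \cite{HM} use it for half-harmonic maps. It has three ingredients: a change of degree in the limit costs a fixed quantum of energy; a bubble of the opposite orientation can be inserted for strictly less than this quantum, wherever the background has non-zero derivative; and a surgery formula computes the new degree. For connections the strict estimate goes back to Taubes \cite{Tau84}, see also \cite{IM,Yin,MR}. Inserting an anti-instanton into an instanton of charge one gives a connection on the trivial bundle with $E<2$, and below this level no bubbles can form.

In \cite{BC,HM} a single insertion suffices, since one then minimizes. Here minimizing would only return a flat connection. We therefore perform the insertion at all the points of a loop, or of a surface, in $X$, and we compute the second Chern class of the family so obtained. We then show that no family of flat connections has this class, so that the Yang--Mills flow cannot bring the whole family to zero energy. The use of non-contractible loops below a compactness threshold is due to Taubes \cite{Tau82b} for monopoles, and it also underlies \cite{SSU}. There the loop rotates a gluing angle, whereas our families move the bubble through the homology of $X$.

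The main difficulty for surfaces is that a favourable gluing angle cannot in general be chosen continuously. We overcome this by taking a reducible instanton as background and twisting it by its own stabilizer. The Chern number of the family is then $(c_1-3e)[S]$, where $S$ is the surface and $c_1$ is the first Chern class of the symplectic form $\omega_g$ on $\{\omega_g\ne0\}$. This explains the exceptional role of $\CP$.

Some topological assumption is needed in order to have solutions with $0<E<2$. There are none on the round $\sph^4$, by the gap theorem of Gursky, Kelleher and Streets \cite{GKS}, recently improved by Waldron and Yin \cite{WY}. We leave open the existence of non-minimal solutions for general metrics on integral homology spheres, and for the metrics on definite manifolds with $H_1(X;\Z)=0$ which are not covered by Theorem \ref{thmsurf}. We also do not obtain irreducible solutions when the intersection form is indefinite.

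\section{Charge for families of connections}

Let $S$ be a finite connected cell complex of dimension at most $2$. A \emph{family over $S$} is an $SU(2)$-bundle $\V\to S\times X$, smooth along $X$, together with connections $A_s$ on $\V|_{\{s\}\times X}$ depending continuously on $s$ in the $C^\infty$ topology. We set $\kappa(\V):=-c_2(\V)\in H^4(S\times X;\Z)$. If $S$ is a closed oriented manifold of dimension $q\in\{1,2\}$, we define
$$\mu(\V,\alpha):=\big(\kappa(\V)\cup\alpha\big)[S\times X],\qquad\alpha\in H^q(X;\R).$$
This is Donaldson's $\mu$-map \cite[Ch.~5]{DK}, up to sign and Poincar\'e duality.

\begin{prop}\label{p:flat}
There is $\ve_0=\ve_0(X,g)>0$ such that every family with $\sup_{S\times X}|F_{A_s}|\le\ve_0$ has the following properties.
\begin{enumerate}
\item[(i)] If $S=\sph^1$, then $\mu(\V,\cdot)=0$.
\item[(ii)] If $S$ is a closed oriented surface and $b^-(X)=0$, then $\mu(\V,\cdot)=0$.
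\item[(iii)] If $b_1(X)=0$ and some $A_{s_0}$ has trivial holonomy, then $\V$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: The universal flat family.} Cover $X$ by geodesically convex balls $U_1,\dots,U_n$, and take $\chi_l\in C_c^\infty(U_l)$ with $\sum\chi_l^2=1$. Let $\M G$ be the compact manifold of collections $h=(h_{lm})$ of unit quaternions, indexed by the pairs with $U_l\cap U_m\ne\emptyset$, such that $h_{ll}=1$ and $h_{ml}=h_{lm}^{-1}$. Let $\M Z\subset\M G$ be the real algebraic set of cocycles:
$$h_{lm}h_{mp}=h_{lp}\quad\text{whenever }U_l\cap U_m\cap U_p\neq\emptyset .$$
For $h\in\M Z$ the quaternionic Hermitian matrix
$$P(h,x):=\big(\chi_l(x)\chi_m(x)h_{lm}\big)_{l,m}$$
is the orthogonal projection onto a line in $\HH^n$, spanned for $x\in U_p$ by the unit vector $v=(\chi_lh_{lp})_l$. Being triangulable, $\M Z$ is a retract of a neighbourhood $\M O\subset\M G$. If $\M O$ is small, the top eigenline of $P$ defines a smooth $SU(2)$-bundle $\mathbb U\to\M O\times X$, which we endow with the connection induced from $\HH^n$. For $h\in\M Z$ this connection is flat on $\{h\}\times X$, because there $v^*dv=\sum\chi_ld\chi_l=0$.

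\medskip\noindent\textbf{Step 2: $\V$ is a pull-back of $\mathbb U$.} Since $\dim S\le2$, the bundle $\V$ is trivial over $S\times\{x\}$ for every $x$. Trivialize it over the centre of $U_l$, and then over $S\times U_l$ by radial parallel transport. The connection forms are bounded by $C\ve_0$. Hence the transition functions $h_{lm}(s,x)$ oscillate by at most $C\ve_0$ as $x$ ranges in the convex set $U_l\cap U_m$. Freezing $x$ in each intersection, we get a continuous map $S\to\M G$ which satisfies the cocycle equations up to $C\ve_0$. By compactness, its image is as close to $\M Z$ as we wish if $\ve_0$ is small. Composing with the retraction gives $f:S\to\M Z$.

Now $\V$ is isomorphic to the image of the projection $(\chi_l\chi_mh_{lm}(s,x))$, which is uniformly close to $P(f(s),x)$. Therefore
\begin{equation}\label{pullback}
\V\cong(f\times\mathrm{id})^*\mathbb U .
\end{equation}

\medskip\noindent\textbf{Step 3: Proof of (iii).} If $b_1(X)=0$, the trivial representation is isolated in $\mathrm{Hom}(\pi_1(X),SU(2))$. Indeed, if $\rho_j\to1$ with $\rho_j\ne1$, suitable multiples of $\rho_j-1$ would subconverge to a non-zero homomorphism $\pi_1(X)\to(\HH,+)$. Hence the set $\M Z_0$ of cocycles with trivial holonomy is open and closed in $\M Z$. It contains $f(s_0)$, and so it contains $f(S)$. Each $h\in\M Z_0$ can be written uniquely as $h_{lm}=u_lu_m^{-1}$ with $u_1=1$, and $(\chi_lu_l)_l$ is a unit section of $\mathbb U$ over $\M Z_0\times X$. We conclude by \eqref{pullback}.

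\medskip\noindent\textbf{Step 4: Proof of (i) and (ii).} Represent $\alpha$ by a closed $q$-form, and let $\mathbb F$ be the curvature of $\mathbb U$. Integration over $X$ gives a smooth closed $q$-form on $\M O$,
$$\Theta:=\frac1{4\pi^2}\int_X\langle\mathbb F\wedge\mathbb F\rangle\wedge\alpha,$$
and $\mu(\V,\alpha)=\pm[\Theta](f_*[S])$. By \cite{OS}, $\M Z$ has a triangulation whose closed simplices are parametrized by semialgebraic $C^1$ maps. Such maps are smooth on a dense open set. It therefore suffices to show that $\Theta$ pulls back to zero under every smooth map $D\to\M G$ with values in $\M Z$, where $D\subset\R^q$ is open.

Over $D\times X$ the connection restricts to a flat connection $A$ on each slice $\{s\}\times X$. If $q=1$, then $\mathbb F=ds\wedge a$ and $\langle\mathbb F\wedge\mathbb F\rangle=0$, which proves (i). If $q=2$, then
$$\mathbb F=ds^1\wedge a+ds^2\wedge b+\phi\,ds^1\wedge ds^2,\qquad\langle\mathbb F\wedge\mathbb F\rangle=-2\,ds^1\wedge ds^2\wedge\langle a\wedge b\rangle,$$
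where $a,b$ are $1$-forms along $X$ with values in the adjoint bundle. The Bianchi identity gives $d_Aa=d_Ab=0$. Differentiating $d_Aa=0$ covariantly in $s^1$ shows that $[a\wedge a]$ is $d_A$-exact, while $[b\wedge b]$ is $d_A$-closed. The bracket of $\im\HH$ is twice the cross product, so in an orthonormal basis
$$\langle[a\wedge a]\wedge[b\wedge b]\rangle=8\sum_{l,m}a^l\wedge a^m\wedge b^l\wedge b^m=-8\,\langle a\wedge b\rangle\wedge\langle a\wedge b\rangle .$$
By Stokes' theorem the class of the closed form $\langle a\wedge b\rangle$ has square zero. Since $b^-(X)=0$, this form is exact. Thus $\int_X\langle a\wedge b\rangle\wedge\alpha=0$, and (ii) follows.
\end{proof}

\section{Charge jumps and surgeries}

\subsection{No jumps below the energy $2$}

The quantum of energy is provided by the following result.

\begin{thmx}[Gursky--Kelleher--Streets \cite{GKS}]\label{thmGKS}
An $SU(2)$ Yang--Mills connection on the round $\sph^4$ is either an instanton or satisfies $E\ge|\kappa|+2$.
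\end{thmx}

By \eqref{charge}, every non-flat Yang--Mills connection on $\sph^4$ thus has $E^+\ge1$ or $E^-\ge1$.

We shall deform families by the Yang--Mills flow $\partial_tA=-d_A^*F_A$, and we recall the facts that we need from \cite{Str,Sch,CS}, see also \cite[\S6.3]{DK} and \cite{Wal}.
\begin{enumerate}
\item[(F1)] A smooth initial connection has a unique smooth solution on a maximal interval $[0,T)$. The solution is gauge equivariant, depends continuously on the initial connection on compact time intervals, and satisfies $\frac d{dt}E=-\frac1{2\pi^2}\|\partial_tA\|^2_{L^2}$.
\item[(F2)] One of the following holds. Either $T=\infty$ and, for some $t_j\to\infty$, the connections $A(t_j)$ converge smoothly modulo gauge to a Yang--Mills connection on the same bundle. Or, for some $t_j\to T$, suitable blow-ups of $A(t_j)$ converge locally modulo gauge to a non-flat Yang--Mills connection of finite energy on $\R^4$. The latter extends to $\sph^4$ by \cite{Uhl}.
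\item[(F3)] There are $\ve_1>0$ and constants $C_k$, depending on $(X,g)$, such that if $E(A(t))\le\ve_1$ and $t+1<T$, then $\sup_X|\nabla^kF_{A(t+1)}|^2\le C_kE(A(t))$ for all $k\ge0$.
\end{enumerate}

The next observation is in the spirit of the parabolic gap theorems of Dayaprema and Waldron \cite{DW}.

\begin{prop}\label{p:jump}
If the bundle is trivial and $E(A(0))<2$, then the first alternative in (F2) holds.
\end{prop}

\begin{proof}
By \eqref{charge}, $E^\pm(A(t))=\frac12E(A(t))\le\frac12E(A(0))<1$. By scale invariance and lower semicontinuity, a blow-up limit would have $E^+<1$ and $E^-<1$. This contradicts Theorem \ref{thmGKS}.
\end{proof}

We call a family \emph{subcritical} if each $\V|_{\{s\}\times X}$ is trivial and $E(A_s)<2$ for every $s\in S$.

\begin{cor}\label{c:flat}
Assume that every Yang--Mills connection with $E<2$ on the trivial bundle over $(X,g)$ is flat. Then (i)--(iii) of Proposition \ref{p:flat} hold for every subcritical family.
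\end{cor}

\begin{proof}
By (F1) and Proposition \ref{p:jump}, the flow defines families $A_s(t)$ on the same bundle $\V$ for all $t\ge0$, and $E(A_s(t))$ decreases to $0$ for every $s$. By Dini's theorem the convergence is uniform in $s$. By (F3), Proposition \ref{p:flat} applies at a large time. For (iii), notice that flat connections do not move under the flow.
\end{proof}

\subsection{Surgeries}\label{s:surg}

Write $y=y^0+y^1e_1+y^2e_2+y^3e_3\in\HH$, with $(e_1,e_2,e_3)=(i,j,k)$, and set $r=|y|$, $u=y/r$. The self-dual $2$-forms have the oriented basis
$$\sigma_a=dy^0\wedge dy^a+dy^b\wedge dy^c,\qquad(a,b,c)\text{ cyclic}.$$
We set
$$\theta:=u\,du^{-1}=\frac{\im(y\,d\bar y)}{r^2}=-\sum_ae_a\theta_a,\qquad\theta_a:=\frac{\iota_y\sigma_a}{r^2},$$
where $\iota_y$ is the contraction with $r\partial_r$. The standard instanton and the standard anti-instanton of scale $\lambda$ are
$$I^+:=\frac{r^2}{1+r^2}\,\theta,\qquad I^-_\lambda:=\frac{\lambda^2}{\lambda^2+r^2}\,\theta .$$
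Both have energy $1$. The first is self-dual, with curvature $-2(1+r^2)^{-2}\sum e_a\sigma_a$. The second is anti-self-dual, and the gauge transformation $u$ removes its singularity, since
\begin{equation}\label{inner}
u^{-1}I^-_\lambda u+u^{-1}du=\frac{\im(\bar y\,dy)}{\lambda^2+r^2}.
\end{equation}

Let $A$ be a smooth connection on $V\to X$ and let $x\in X$. A \emph{gluing angle} at $x$ is a linear map $R:\Lambda_x^+\to\ad V_x$ such that $R\sigma_a=e_a$ for some oriented orthonormal frame of $T_xX$ and some frame of $V_x$. The gluing angles at $x$ form a copy of $SO(3)$. Writing $F_A^+(x)=\sum F_a\sigma_a$, we set
$$\langle F_A^+(x),R\rangle:=\sum_a\langle F_a,R\sigma_a\rangle .$$
The two frames determine normal coordinates $y$ and a radial gauge around $x$. Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For small $\lambda>0$ and $\delta:=\lambda^{1/3}$ define
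\begin{equation}\label{defglue}
A_{x,R,\lambda}:=\chi(r/\delta)\,I^-_\lambda+\big(1-\chi(r/\lambda)\big)A\qquad\text{for }0<r\le2\delta,
\end{equation}
and $A_{x,R,\lambda}:=A$ elsewhere on $X\setminus\{x\}$. By \eqref{inner}, this extends to a smooth connection on a new bundle, of charge $\kappa(V)-1$.

The frames which give the same $R$ differ by $y\mapsto py\bar q$ on $T_xX$ and by $p$ on $V_x$, for unit quaternions $p,q$. Under this change $\theta\mapsto p\theta\bar p$ and $u\mapsto pu\bar q$. Hence both the new bundle and the connection depend only on $(A,x,R,\lambda)$, and the construction can be carried out in families.

\begin{prop}\label{p:surg}
Let $(\V_0,A_s)$ be a family over $S$. Let $x:S\to X$ be continuous, with graph $\Gamma\subset S\times X$, and let $R(s)$ be a continuous choice of gluing angles at $x(s)$. Then the bundle $\V$ of the family $(A_s)_{x(s),R(s),\lambda}$ satisfies
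\begin{equation}\label{eq:surg}
\kappa(\V)=\kappa(\V_0)-[\Gamma].
\end{equation}
Here $[\Gamma]\in H^4(S\times X;\Z)$ is the image of the Thom class of $\Gamma$, co-oriented by $X$.
\end{prop}

\begin{proof}
The two bundles agree outside $\Gamma$. Hence $\kappa(\V)-\kappa(\V_0)$ comes from $H^4(S\times X,(S\times X)\setminus\Gamma;\Z)$, which is generated by the Thom class. It is thus a multiple of $[\Gamma]$, and restricting to one slice $\{s\}\times X$ shows that the multiple is $-1$.
\end{proof}

\section{Proof of Theorem \ref{thmloop}}

The following is a version of Taubes' estimate \cite{Tau84}, and it plays the role of \cite[Lemma 4.1]{HM}. We give a proof because we need both its uniformity and the exact sign of the leading term.

\begin{lem}\label{strict}
As $\lambda\to0$,
$$E(A_{x,R,\lambda})=E(A)+1+2\lambda^2\langle F_A^+(x),R\rangle+O(\lambda^{7/3}).$$
The error term is uniform as long as $g$, in normal coordinates, and $A$, in radial gauge, remain bounded in $C^2$ on a ball of fixed radius.
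\end{lem}

\begin{proof}
Call $I$ and $B$ the two summands in \eqref{defglue}, so that the curvature is $F_I+F_B+[I\wedge B]$. The metric is Euclidean up to $O(r^2)$, and $A=\frac12\iota_yF_A(x)+O(r^2)$. On $\{r\le2\delta\}$ we have
$$|F_I|\le\frac{C\lambda^2}{(\lambda+r)^4},\qquad|F_B|+|d_IB|\le C,\qquad|[I\wedge B]|\le\frac{C\lambda^2}{(\lambda+r)^2}.$$
Denoting by $(\cdot,\cdot)$ and $\|\cdot\|$ the $L^2$ product and norm on this ball, we obtain
\begin{gather*}
\|F_B\|^2=\|F_A\|^2+O(\lambda^4),\qquad\|[I\wedge B]\|^2=O(\lambda^4|\log\lambda|),\\
(F_B,[I\wedge B])=O(\lambda^2\delta^2).
\end{gather*}
On $\{r\le\delta\}$ the form $F_I$ is anti-self-dual for the Euclidean metric, so its $g$-self-dual part is bounded by $Cr^2|F_I|$. From $|F_I|^2dv_g=-\langle F_I\wedge F_I\rangle+2|F_I^+|^2dv_g$ we get
$$\|F_I\|^2=4\pi^2+O(\lambda^4\delta^{-4}).$$

It remains to compute
$$2(F_I,F_B+[I\wedge B])=2(F_I,d_IB+B\wedge B).$$
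Dropping $B\wedge B$ and replacing $g$ by the Euclidean metric changes this by $O(\int r^2|F_I|)=O(\lambda^2\delta^2)$. Integrating by parts, we are left with $2(d_I^*F_I,B)$. Since $I^-_\lambda$ is Yang--Mills, $d_I^*F_I$ is supported in $\{\delta\le r\le2\delta\}$, where
$$d_I^*F_I=d^*d(\varphi\theta)+O(\lambda^4\delta^{-7}),\qquad\varphi:=\lambda^2r^{-2}\chi(r/\delta),$$
and $|d^*d(\varphi\theta)|\le C\lambda^2\delta^{-5}$. Hence
\begin{equation}\label{cross}
2(d_I^*F_I,B)=\int_{\delta\le r\le2\delta}\langle d^*d(\varphi\theta),\iota_yF_A(x)\rangle\,dy+O(\lambda^2\delta+\lambda^4\delta^{-2}).
\end{equation}
The integral is conformally invariant, so we evaluate it on $\R\times\sph^3$, with $t=\log r$. The $\theta_a$ form an orthonormal coframe of $\sph^3$ consisting of eigenforms of $*d$ with eigenvalue $2$, whence $d^*d(\varphi\theta)=(-\varphi_{tt}+4\varphi)\theta$. Moreover $\iota_yF_A^+(x)=e^{2t}\sum F_a\theta_a$. The form $\iota_yF_A^-(x)$ belongs to the eigenvalue $-2$ and does not contribute. The integral in \eqref{cross} therefore equals
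$$-2\pi^2\sum_a\langle e_a,F_a\rangle\Big[(2\varphi-\varphi_t)e^{2t}\Big]_{t=\log\delta}^{t=\log2\delta}=8\pi^2\lambda^2\langle F_A^+(x),R\rangle .$$
With $\delta=\lambda^{1/3}$ all the errors are $O(\lambda^{7/3})$, and we conclude upon dividing by $4\pi^2$.
\end{proof}

Accordingly, we define the set of \emph{favourable} gluing data
$$\M N(A):=\{(x,R):\langle F_A^+(x),R\rangle<0\}.$$

\begin{cor}\label{c:est}
In the setting of Proposition \ref{p:surg}, assume that every $A_s$ is self-dual of charge one and that $(x(s),R(s))\in\M N(A_s)$. Then the glued family is subcritical for all sufficiently small $\lambda$.
\end{cor}

\begin{proof}
The glued connections have charge $0$. Since $E(A_s)=1$ and $S$ is compact, Lemma \ref{strict} gives the energy bound.
\end{proof}

\begin{lem}\label{l:loops}
Let $A$ be self-dual and not flat. Then $\M N(A)$ is non-empty and connected, and $\pi_1(\M N(A))\to\pi_1(X)$ is onto.
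\end{lem}

\begin{proof}
Pull everything back to the universal cover $\tilde X$. It suffices to show that the pull-back $\tilde{\M N}$ of $\M N(A)$ is non-empty and connected.

First, $\Omega:=\{F_A\neq0\}\subset\tilde X$ is connected. Indeed, let $\Omega'$ be a component, and set $\phi:=F_A$ on $\Omega'$ and $\phi:=0$ elsewhere. As $F_A$ vanishes on $\partial\Omega'$, the form $\phi$ is locally Lipschitz. It is self-dual and satisfies $d_A\phi=0$ almost everywhere. It thus solves $(d_Ad_A^*+d_A^*d_A)\phi=0$ and is smooth. By unique continuation \cite{Aro} it cannot vanish on a non-empty open set, so there is no other component.

Next, fix $x\in\Omega$. The function $R\mapsto\langle F_A^+(x),R\rangle$ on $SO(3)$ has mean zero. It is not identically zero, since $SO(3)$ spans the space of $3\times3$ matrices, so it takes negative values. Under $SO(3)=\mathbb{RP}^3$ it is a quadratic form in a unit quaternion. Its negative set retracts onto the projectivization of the sum of the negative eigenspaces, and hence is connected. So $\tilde{\M N}\to\Omega$ is an open surjection with connected fibres and connected base, and the claim follows.
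\end{proof}

The assumption $b^-(X)=0$ provides the background.

\begin{thmx}[Taubes \cite{Tau82}, see also {\cite[\S7.2]{DK}}]\label{thmT}
Let $b^-(X)=0$ and $x_0\in X$. For every metric there are self-dual connections $A_j$ of charge one which converge modulo gauge to the product connection, smoothly on compact subsets of $X\setminus\{x_0\}$.
\end{thmx}

When $H_1(X;\Z)$ is finite we shall also need to know that the two bubbles can be made to annihilate each other.

\begin{lem}\label{l:join}
Let $b^-(X)=0$. After multiplying $g$ by a constant, there are a self-dual connection $A$ of charge one, $(x,R)\in\M N(A)$ and $\rho>0$ with the following property. For every $\lambda\in(0,\rho]$, a subcritical family over an interval joins $A_{x,R,\lambda}$ to a connection with trivial holonomy.
\end{lem}

\begin{proof}
\textbf{Step 1: Blow-up.} Take $A_j$ as in Theorem \ref{thmT}, and let $x_j\to x_0$ be maximum points of $|F_{A_j}|$. Let $g_j$ be the constant multiple of $g$ for which this maximum equals $|F_{I^+}(0)|$. In $g_j$-normal coordinates and radial gauge, a subsequence converges in $C^\infty_{\mathrm{loc}}(\R^4)$ to a non-flat self-dual connection of energy at most $1$. By \cite{Uhl} and the classification of charge one instantons \cite[\S3.4]{DK}, we can choose the frames so that the limit is $I^+$.

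These frames define gluing angles $R_j$ with $\langle F^+_{A_j}(x_j),R_j\rangle\to-6$. By the uniformity in Lemma \ref{strict} there is $\rho>0$ such that, gluing with respect to $g_j$,
\begin{equation}\label{unif}
E\big((A_j)_{x_j,R_j,\lambda}\big)\le2-\lambda^2\qquad\text{for }0<\lambda\le\rho\text{ and }j\text{ large}.
\end{equation}
It thus suffices to find the path for $B_j:=(A_j)_{x_j,R_j,\rho}$, for one large $j$.

\medskip\noindent\textbf{Step 2: Annihilation.} The $B_j$ converge in $C^\infty_{\mathrm{loc}}(\R^4)$ to a connection $B$ which equals $I^+$ outside a ball. Since $E(A_j)=E(I^+)$, we have $E(B_j)\to E(B)$. So $B$ extends to the trivial bundle over $\sph^4$, with $E(B)<2$.

By Proposition \ref{p:jump} and Theorem \ref{thmGKS}, the flow on the round sphere brings $B$ arbitrarily close in $C^\infty$ to a flat connection. Appending a straight segment, we obtain a subcritical path $B+c_\tau$, $\tau\in[0,1]$, with $c_0=0$ and $B+c_1$ flat. Cutting off $c_\tau$ in a ball of radius $\eta$ around $\infty\in\sph^4$ changes the curvatures by $O(\eta)$ in $L^2$. So, given $\ve>0$, we may assume that the $c_\tau$ are supported in a fixed compact subset of $\R^4$, that the path is subcritical, and that $E(B+c_1)<\ve$.

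For large $j$ the path $B_j+c_\tau$ is then defined on $X$, and $E(B_j+c_\tau)\to E(B+c_\tau)$ uniformly in $\tau$. By a diagonal argument, $B_j$ is joined by a subcritical path to a connection $B_j'$ such that $E(B_j')\to0$ and $B_j'=A_j$ outside balls shrinking to $x_0$.

\medskip\noindent\textbf{Step 3: The holonomy.} Run the flow of the metric $g$ from $B_j'$ up to time $1$, and call $B_j''$ the result. By (F3) and Uhlenbeck's compactness theorem \cite[\S4.4]{DK}, a subsequence of $B_j''$ converges smoothly modulo gauge to a flat connection $B''$. By (F1), $\|B_j''-B_j'\|_{L^2}\to0$.

Let $U$ be a small ball around $x_0$. By Theorem \ref{thmT} there are unit sections $\psi_j$ over $X\setminus U$ with $\nabla_{B_j'}\psi_j\to0$ in $L^2$, and then also $\nabla_{B_j''}\psi_j\to0$ in $L^2$. In the gauges in which $B_j''$ converges, they subconverge to a parallel unit section for $B''$. Since $\pi_1(X\setminus U)=\pi_1(X)$, the holonomy of $B''$ is trivial. For large $j$ the segment from $B_j''$ to $B''$ is subcritical, and it completes the path.
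\end{proof}

\noindent\emph{Proof of Theorem \ref{thmloop} (completed).}
Assume that all Yang--Mills connections with $E<2$ on the trivial bundle are flat. Take $A$, $(x,R)$ and $\rho$ as in Lemma \ref{l:join}. Choose $\gamma\in H_1(X;\Z)\setminus\{0\}$, of infinite order if $b_1(X)>0$. By Lemma \ref{l:loops} there is a loop in $\M N(A)$, based at $(x,R)$, whose projection to $X$ represents $\gamma$.

Glue along this loop, with the constant background $A$ and a small $\lambda\le\rho$. By Corollary \ref{c:est} we obtain a subcritical family $\V$ over $\sph^1$. By \eqref{eq:surg}, the K\"unneth component of $\kappa(\V)$ in
$$H^1(\sph^1;\Z)\otimes H^3(X;\Z)\cong H^3(X;\Z)$$
is, up to sign, the Poincar\'e dual of $\gamma$.

If $b_1(X)>0$, then $\mu(\V,\alpha)=\pm\alpha(\gamma)\neq0$ for some $\alpha\in H^1(X;\R)$, contradicting part (i) of Corollary \ref{c:flat}. If $b_1(X)=0$, attach to $\sph^1$ the interval given by Lemma \ref{l:join}. The enlarged family is subcritical and contains a connection with trivial holonomy. By part (iii) of Corollary \ref{c:flat} its bundle is trivial, contradicting $\gamma\neq0$.

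Hence there is a Yang--Mills connection with $0<E<2$ on the trivial bundle. If it were reducible, its curvature would be an ordinary harmonic $2$-form, hence self-dual, and \eqref{charge} would give $E=0$.\hfill$\square$

\section{Proof of Theorems \ref{mainthm} and \ref{thmsurf}}

Assume the hypotheses of Theorem \ref{thmsurf} and write $\omega=\omega_g$. Let $L\to X$ be a Hermitian line bundle with $c_1(L)=e$, endowed with a connection of curvature $-2\pi i\omega$. It induces a self-dual connection of charge $e^2=1$ on $L\otimes_{\mathbb C}\HH$. The adjoint bundle is $\R i\oplus L^2$, where $L^2$ corresponds to the plane with oriented basis $(j,k)$.

On $\Omega:=\{\omega\ne0\}$ the form $\omega$ is symplectic and $\Lambda^+=\R\omega\oplus N$. We orient the plane bundle $N$ by $(\sigma_2,\sigma_3)$, in frames where $\omega$ is a positive multiple of $\sigma_1$. In such a frame the canonical bundle is spanned by
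$$\zeta=(dy^0+i\,dy^1)\wedge(dy^2+i\,dy^3)=\sigma_2+i\sigma_3 .$$
Since $\mathrm{Re}\,\zeta=\sigma_2$ and $\mathrm{Re}(i\zeta)=-\sigma_3$, the bundle $N$ is the anticanonical bundle. Its Euler class is therefore the first Chern class $c_1\in H^2(\Omega;\Z)$ of the symplectic form.

\begin{prop}\label{p:family}
Let $S$ be a closed connected oriented surface, and let $x:S\to\Omega$ be a smooth map such that $x^*c_1[S]$ is even. Then there is a subcritical family $\V$ over $S$ with
$$\mu(\V,e)=x^*(c_1-3e)[S].$$
\end{prop}

\begin{proof}
Let $M\to S$ be a Hermitian line bundle with
\begin{equation}\label{degM}
2\deg M=x^*(c_1-2e)[S].
\end{equation}
Set $\M L:=M\otimes L\to S\times X$ and $\V_0:=\M L\otimes_{\mathbb C}\HH$. The connection of $L$ makes $\V_0$ a family of self-dual connections of charge one. By \eqref{degM} there is an isomorphism of oriented Euclidean plane bundles
$$x^*N\cong M^2\otimes x^*L^2=\M L^2|_\Gamma .$$
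Let $R(s)$ be the gluing angle which sends $\sigma_1=\sqrt2\,\omega/|\omega|$ to $i$ and is a positive multiple of this isomorphism on $N$. It depends continuously on $s$, and
$$\langle F^+(x(s)),R(s)\rangle=-\sqrt2\,\pi\,|\omega(x(s))|<0 .$$
By Corollary \ref{c:est}, the glued family $\V$ is subcritical for small $\lambda$. By \eqref{eq:surg},
$$\kappa(\V)=(e+c_1(M))^2-[\Gamma].$$
Using $e^2=1$ and \eqref{degM}, we find
$$\mu(\V,e)=2\deg M-x^*e[S]=x^*(c_1-3e)[S].$$
\end{proof}

\noindent\emph{Proof of Theorem \ref{thmsurf}.}
It suffices to find $x:S\to\Omega$ such that $x^*c_1[S]$ is even and $x^*(c_1-3e)[S]\neq0$. Indeed, Proposition \ref{p:family} and part (ii) of Corollary \ref{c:flat} then give a Yang--Mills connection with $0<E<2$, which is irreducible as in the proof of Theorem \ref{thmloop}.

\medskip\noindent\emph{Case (i).} Near a transverse zero, $\{\omega=0\}$ is a smooth curve. Let $S$ be the boundary of a small $3$-disk transverse to it. Trivializing $\Lambda^+$ over the disk, the map $\omega/|\omega|:S\to\sph^2$ has degree $\pm1$ and pulls $T\sph^2$ back to $N$. Hence $c_1[S]=\pm2$, while $e[S]=0$.

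\medskip\noindent\emph{Case (ii).} Now $(X,\omega)$ is a closed symplectic manifold. Denoting by $\mathrm{eul}$ and $\mathrm{sign}$ the Euler characteristic and the signature,
$$c_1^2=2\,\mathrm{eul}(X)+3\,\mathrm{sign}(X)=4+5b_2(X).$$
Suppose that $c_1=3e$ in $H^2(X;\R)$. Then $b_2(X)=1$ and $c_1\cdot[\omega]>0$. By a theorem of Liu \cite{Liu} and Ohta--Ono \cite{OO}, a closed symplectic four-manifold with $c_1\cdot[\omega]>0$ is diffeomorphic to $\CP$, to an $\sph^2$-bundle over a surface, or to a blow-up of one of these. As $b_2(X)=1$, it would be $\CP$, which we have excluded.

Hence $c_1-3e$ is non-zero on some class in $H_2(X;\Z)$. We let $S$ be a connected surface representing twice this class.\hfill$\square$

\medskip

\noindent\emph{Proof of Theorem \ref{mainthm}.}
If the intersection form is indefinite, then, being unimodular, it represents zero \cite[Ch.~V]{Ser}. So there is a line bundle $L$ such that $c_1(L)$ has infinite order and square zero. For any metric, a connection on $L$ with harmonic curvature induces a non-flat Yang--Mills connection on $L\otimes_{\mathbb C}\HH$, and this bundle is trivial.

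Otherwise orient $X$ so that $b^-(X)=0$. If $H_1(X;\Z)\ne0$, we apply Theorem \ref{thmloop}. If $H_1(X;\Z)=0$, then $H_3(X;\Z)=0$ and $H_2(X;\Z)$ is free. Since $X$ is not a homology sphere, $b^+(X)>0$. We conclude by Theorem \ref{thmsurf} and Proposition \ref{p:generic} below.\hfill$\square$

\appendix

\section{Appendix}

\subsection{Zeros of self-dual harmonic forms}

Generic transversality of self-dual harmonic forms is due to Honda \cite{Hon} and LeBrun \cite{LeB}. We need a weaker statement, but for a prescribed cohomology class, so we include a proof.

\begin{lem}\label{l:jets}
Let $b^-(X)=0$ and $x_0\in X$, and let $U\subset X\setminus\{x_0\}$ be a non-empty open set. There is a real $1$-form $b$ such that $d^-b$ has compact support in $U$, $db(x_0)=0$, and $\nabla db(x_0)$ has rank $3$.
\end{lem}

\begin{proof}
We first find such a form locally. On $\R^4$ the forms $\sigma_1,\sigma_2,\sigma_3$ and $y^1\sigma_1+y^2\sigma_2-2y^3\sigma_3$ are exact and self-dual, and the last one has a transverse zero at the origin. The blow-ups of $g$ at $x_0$ converge smoothly to the Euclidean metric on the ball of radius $2$. Extend them to a convergent sequence of metrics on $\sph^4$. There $d^-$ is onto, with uniformly bounded right inverses in H\"older spaces. Cutting off the anti-self-dual errors of the four forms and applying these inverses, we obtain exact self-dual forms on the unit ball which converge in $C^1$ to the given ones. Subtract from the fourth a small linear combination of the other three, so that it vanishes at the origin. This gives a germ $b_0$ at $x_0$ such that $d^-b_0=0$ and $db_0$ has a transverse zero at $x_0$.

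It remains to show that the $1$-jet of $db_0$ at $x_0$ is that of $db$, for some global $b$ with $d^-b$ compactly supported in $U$. Let $T$ be a linear functional on $1$-jets of $2$-forms at $x_0$ which annihilates all such $db$. We must prove that $T(db_0)=0$.

On $X$ the operator $d^-$ is onto, because $b^-(X)=0$, and $d^-b=0$ implies $db=0$ by Stokes' theorem. Hence
$$v(d^-b):=T(db)$$
defines a distributional section $v$ of $\Lambda^-$. It vanishes on $U$ and satisfies $d^*v=0$ on $X\setminus\{x_0\}$, where it is therefore smooth and harmonic. By unique continuation $v$ is supported at $x_0$. Extending $b_0$ to $X$ by a cut-off, we get $T(db_0)=v(d^-b_0)=0$.
\end{proof}

\begin{prop}\label{p:generic}
Let $b^-(X)=0$ and $e^2=1$. The metrics $g$ for which $\omega_g$ has either no zeros or at least one transverse zero form an open and dense set in the $C^\infty$ topology.
\end{prop}

\begin{proof}
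Openness follows since $\omega_g$ depends continuously on $g$ in $C^1$. For density, assume that $\omega=\omega_g$ vanishes at some point $x_0$. Apply Lemma \ref{l:jets} with $U\Subset\{\omega\neq0\}$, and set $\omega_t:=\omega+t\,db$. This form is closed, represents $e$, and is self-dual outside a compact subset of $U$. It vanishes at $x_0$, where its derivative has rank $3$ for all but finitely many $t$.

Conformal structures near $[g]$ correspond, through their bundles of self-dual forms, to graphs of small bundle maps $\Lambda^+\to\Lambda^-$, see \cite[\S1.1.5]{DK}. For small $t$ consider the map given by
$$\sigma\mapsto\frac{\langle\sigma,\omega_t^+\rangle}{|\omega_t^+|^2}\,\omega_t^-\quad\text{on }U,$$
and by zero elsewhere. It defines metrics $g_t\to g$ for which $\omega_t$ is self-dual, hence harmonic. So $\omega_{g_t}=\omega_t$ has a transverse zero for all small $t\ne0$.
\end{proof}

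\end{document}
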